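\documentclass[fleqn]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[a4paper]{geometry}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\d{\mathrm d}
\def\i{\mathrm i}
\def\e{\mathrm e}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Div}{div}
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}
\begin{document}
\title[Non-trapping periodic obstacles]
{On exponential growth of waves outside a periodically moving non-trapping obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We construct a smooth, strictly star-shaped obstacle in $\R^n$, $n\ge3$, which moves periodically with arbitrarily small speed and traps no rays, but outside of which the Dirichlet problem for the wave equation has solutions with exponentially growing local energy. Thus the non-trapping condition does not exclude Floquet multipliers outside the unit circle. The same is shown for time-periodic media. The proof combines a normal form for high frequencies with a Floquet analysis of bounded frequencies.
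\end{abstract}
\maketitle

Outside a fixed obstacle the decay of waves is governed by geometric optics. If no ray is trapped, the local energy decays uniformly; see \cite{Mor61} for star-shaped obstacles and \cite{MRS77}, \cite{MS78} for the general theory. If the obstacle moves, the energy is no longer conserved. Cooper and Strauss \cite{CS76} proved boundedness and local decay under a star-shapedness condition for slow motions, where the admissible speed depends on the shape. In \cite{CS82} they developed the scattering theory for periodic motions, see also \cite{Pet89}. For a non-trapping periodic obstacle in odd dimensions solutions have local expansions into Floquet modes, and at most finitely many of these modes grow.

Whether such an obstacle can have a growing mode at all has, to our knowledge, remained open. In decay and Strichartz estimates the absence of growing modes is a hypothesis made in addition to non-trapping, see \cite{Pet89}, \cite{Pet06} and, for time-periodic metrics, \cite{Kian10}. The examples of exponential growth in \cite{PR89} for obstacles and in \cite{CR08} for compactly perturbed metrics rest on a trapped ray along which the frequency is amplified. The example in \cite{CPR09} uses a periodic potential, which confines the waves behind a high barrier.

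We answer the question by showing that there are non-trapping periodic obstacles $\mathcal O(t)$ for which
$$ u_{tt}-\Delta u=0\quad\text{outside }\mathcal O(t),\qquad u=0\quad\text{on }\partial\mathcal O(t) $$
has finite energy solutions with $u(t+T,\cdot)=\varkappa u(t,\cdot)$ and $|\varkappa|>1$. Our obstacles are strictly star-shaped at all times, and their speed is as small as we please. They have a deep slot with vibrating walls. Every ray leaves the slot, while waves near its cut-off frequency are amplified faster than they escape.

The Floquet viewpoint is that of Wirth's treatment of periodic dissipation \cite{Wirth08}. There the monodromy is studied in three zones. A transformation close to the identity removes the oscillating term for high frequencies, Floquet theory and compactness deal with bounded frequencies, and an expansion at $\xi=0$ leads to a heat equation. Our proof has three similar zones, with $\xi$ the frequency along the slot. The last zone now yields two coupled Schr\"odinger equations, and these are unstable. We also use the conformal coordinates for moving mirrors from \cite{Moore70} and a maximum principle argument of the kind which turns quasimodes into resonances \cite{SV95}. Parametric growth itself is well known for spatially constant coefficients \cite{Yag01} and for closed vibrating cavities \cite{CDM01}.

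The note has two parts. In Section~\ref{sec1} we construct the obstacle and find an eigenvalue of its monodromy operator outside the unit circle, see Theorem~\ref{thm1}. In Section~\ref{sec2} we show that strictly star-shaped periodic obstacles are always non-trapping (Theorem~\ref{thm2}) and deduce the main result, Theorem~\ref{thm3}. Theorem~\ref{thm4} is its counterpart for periodic media.

\section{Construction of Floquet solutions}\label{sec1}

Let $n\ge3$. A \emph{periodic obstacle} is a family of compact sets $\mathcal O(t)=\mathcal O(t+T)\subset\R^n$ with smooth boundary depending smoothly on $t$. We write $\Omega(t)=\R^n\setminus\mathcal O(t)$, denote by $\nu$ the unit normal pointing into $\Omega(t)$ and by $V$ the velocity of the boundary in the direction $\nu$, and require $|V|<1$. The obstacle is \emph{strictly star-shaped} if $x\cdot\nu>0$ on $\partial\mathcal O(t)$ for all $t$. We consider
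\begin{equation}\label{eq:DP}
 u_{tt}-\Delta u=0\quad\text{for }x\in\Omega(t),\qquad u=0\quad\text{for }x\in\partial\Omega(t).
\end{equation}
This problem is well-posed in both time directions in the energy space, the completion of $C_c^\infty(\Omega(t))^2$ in the norm $(\|\nabla u\|_2^2+\|u_t\|_2^2)^{1/2}$. Source terms in $L^1_{\rm loc}(\R;L^2)$ are allowed, and data in $C_c^\infty$ give smooth solutions; see \cite{Pet89} and \cite[Section 24.1]{Hor}. Identities for solutions will be computed for smooth ones and extend, in integrated form, by density. The \emph{monodromy operator} $\mathcal M$ maps Cauchy data at $t=0$ to Cauchy data at $t=T$.

We fix the constants
\begin{equation}
 \omega=2^{1/4},\quad k=\sqrt{\omega^2-1},\quad T=\frac\pi\omega,\quad
 \sigma=-\frac2\pi\sin\pi\omega\in(0,1),\quad \eta=\frac{\sigma}{8\omega}.
\end{equation}
Next we take $\ell$ so large that there is a function
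\begin{equation}\label{eq:plateau}
 \varphi_*\in C_c^\infty(-\ell,\ell)\qquad\text{with}\qquad \|\varphi_*\|_2=1,\quad \|\varphi_*''\|_2\le\sigma/4 .
\end{equation}
Let $X_0=\ell+1$, and let $g\in C_c^\infty(-X_0,X_0)$ be even, non-increasing on $[0,\infty)$ and equal to $1$ on $[-\ell,\ell]$. The smooth function $b(X)=(1-g(X))\sgn X$ satisfies
\begin{equation}\label{eq:bg}
 b'=|g'|,\qquad |b|\le1,\qquad b=0\quad\text{on }[-\ell,\ell].
\end{equation}
The obstacle depends on a small parameter $\eps>0$. All constants below are independent of $\eps$ unless stated otherwise.

Write $x=(x',x_n)$ and $r=|x'|$, and put $R=\eps^{-3}$, $s=r-R$ and $X=\sqrt\eps\,s$. For $R/2\le r\le2R$, $\tau\in\R$ and $|y|\le\pi/2$ we set
\begin{equation}\label{eq:Psi}
\begin{aligned}
 t&=\tau+\eps g(X)\sin2\omega\tau\,\cos2\omega y,\\
 x_n&=\Big(\frac{r^2}{R^2}+\eps b(X)\Big)y+\eps g(X)\cos2\omega\tau\,\sin2\omega y .
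\end{aligned}
\end{equation}
For fixed $r$ the map $(\tau,y)\mapsto(t,x_n)$ is linear if $g(X)=0$ and $C^1$-close to the identity otherwise. Hence \eqref{eq:Psi} is a diffeomorphism onto a region $|x_n|\le h(t,r)$, which we call the \emph{slot}. It commutes with time translation by $T$, and $t=\tau$ for $\tau\in T\mathbb Z$. Setting $y=\pi/2$ and differentiating gives $\partial_th=O(\eps)$ and, by \eqref{eq:bg},
\begin{equation}
 \partial_rh\ge\frac{\pi r}{R^2}+\eps^{3/2}\Big(\frac\pi2b'(X)-(1+O(\eps))|g'(X)|\Big)\ge\frac{\pi r}{R^2}.
\end{equation}
Since $h=\frac\pi2(r/R)^2+O(\eps)$, it follows that $r\partial_rh-h>0$ for small $\eps$.

The latitude $\vartheta=\arctan(h/r)$ therefore has positive $r$-derivative along the wall $x_n=h(t,r)$. So the wall is a polar graph $|x|=\varrho(t,\vartheta)$ over a fixed interval of latitudes. The function $\varrho$ is increasing in $\vartheta$, and it is independent of $t$ near the ends of this interval. We extend it, independently of $t$, to a smooth positive non-decreasing function on $[0,\pi/2]$ which is constant near $0$ and $\pi/2$, and define
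\begin{equation}
 \mathcal O_\eps(t)=\{x : |x|\le\varrho(t,|\vartheta|)\},\qquad \sin\vartheta=x_n/|x|.
\end{equation}
This is a strictly star-shaped periodic obstacle with $V=O(\eps)$. Since $\varrho$ is monotone, the part $|s|<R/4$ of the open slot lies in $\Omega(t)$. The boundary moves only along the walls of
\begin{equation}
 D=\{(s,y) : |X|\le X_0,\ |y|<\pi/2\}.
\end{equation}

The obstacle is invariant under orthogonal transformations of $x'$. Let $Y_m$ be a real spherical harmonic of degree $m$ on $\mathbb S^{n-2}$ with $L^2$-norm one, where
\begin{equation}\label{eq:m}
 |m-kR|\le1/\eps .
\end{equation}
All estimates will be uniform in such $m$. Solutions of the form $u=r^{-(n-2)/2}Y_m(x'/r)\,v(t,r,x_n)$ correspond to a closed invariant subspace $\mathcal H_m$ of the energy space, to which we restrict $\mathcal M$. After integration over the sphere the Lagrangian density of \eqref{eq:DP} is
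\begin{equation}\label{eq:L0}
 \Big(|v_t|^2-|v_{x_n}|^2-\Big|v_r-\frac{n-2}{2r}v\Big|^2-\frac{m(m+n-3)}{r^2}|v|^2\Big)\,\d t\,\d r\,\d x_n .
\end{equation}

\subsection{A normal form for high frequencies}\label{sec11}
We use the coordinates $(\tau,s,y)$ in the slot and $(\tau,x)$ with $\tau=t$ elsewhere. In these coordinates the domain is fixed, and all coefficients are independent of $\tau$ outside $D$. Put
\begin{equation}
 \rho=4\omega g(X)\cos2\omega\tau\,\cos2\omega y,\qquad \alpha=-2\omega g(X)\sin2\omega\tau\,\sin2\omega y .
\end{equation}
For $|s|\le2/\eps$ we have $r/R=1+O(\eps^2)$ and $m(m+n-3)/r^2=k^2+O(\eps^2)$. Up to coefficients of size $O(\eps^{3/2})$, the Jacobian of \eqref{eq:Psi} is $1+\eps b+\eps\rho$ and
\begin{equation}
 v_t=\Big(1-\frac{\eps\rho}2\Big)v_\tau-\eps\alpha v_y,\qquad
 v_{x_n}=\Big(1-\eps b-\frac{\eps\rho}2\Big)v_y-\eps\alpha v_\tau,\qquad v_r=v_s .
\end{equation}
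The terms with $\alpha$ cancel in \eqref{eq:L0}, which becomes $\mathcal L(v)\,\d\tau\,\d s\,\d y$ with
\begin{equation}\label{eq:L}
 \mathcal L(v)=(1+\eps b)|v_\tau|^2-(1-\eps b)|v_y|^2-(1+\eps b+\eps\rho)\big(|v_s|^2+k^2|v|^2\big)+\mathcal R(v).
\end{equation}
Here $\mathcal R$ is a Hermitian form in $(v,v_\tau,v_s,v_y)$. Its coefficients are real and $T$-periodic, and they are $O(\eps^{3/2})$ together with their first derivatives. The point of \eqref{eq:L} is that the oscillating coefficient $\rho$ multiplies neither $|v_\tau|^2$ nor $|v_y|^2$.

Let $\mathcal L(\cdot,\cdot)$ be the associated sesquilinear form and $p=\partial\mathcal L/\partial\bar v_\tau$. We allow a source term $F$ supported in $|s|\le 2/\eps$. The equation then reads
\begin{equation}\label{eq:weak}
 \frac{\d}{\d\tau}\int p\,\bar\varphi=\int\big(\mathcal L(v,\varphi)+F\bar\varphi\big)
\end{equation}
for all $\varphi$ vanishing on the boundary, where the integrals are taken at fixed $\tau$. The energy $E=\int(2\re p\bar v_\tau-\mathcal L(v))$ has the usual density outside $D$. For $|s|\le2/\eps$ its density is $(1+O(\eps))(|v_\tau|^2+|v_s|^2+|v_y|^2+k^2|v|^2)$. Choosing $\varphi=v_\tau$ gives
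\begin{equation}\label{eq:E}
\begin{aligned}
 E'&=-\int_D(\partial_\tau\mathcal L)(v)+2\re\int F\bar v_\tau\\
 &\le\eps\int_D\rho_\tau\big(|v_s|^2+k^2|v|^2\big)+C\eps^{3/2}E+C\|F\|_2E^{1/2},
\end{aligned}
\end{equation}
where $\partial_\tau\mathcal L$ is obtained by differentiating the coefficients.

The term with $v_s$ belongs to waves which travel along the slot, and a second multiplier removes it. Fix a real $\Phi\in C_c^\infty(\R)$ with $\Phi'\ge4\omega^2$ on $[-X_0,X_0]$ and $\Phi'\ge-\eta/2$ everywhere. Put
\begin{equation}
 \phi(s)=\sqrt\eps\,\Phi(X),\qquad Nv=\phi v_s+\tfrac12\phi'v,\qquad P=2\re\int p\,\overline{Nv}.
\end{equation}
Then $P=O(\sqrt\eps)E$. Since $Nv$ vanishes on the walls, we may take $\varphi=Nv$ in \eqref{eq:weak}. The operator $N$ is skew-symmetric, so the part of \eqref{eq:L} with $\eps=0$ contributes
\begin{equation}
 -2\int\phi'|v_s|^2-\re\int\phi''v_s\bar v=-2\eps\int\Phi'(X)|v_s|^2+O(\eps^{3/2})E
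\end{equation}
to $P'$. The remaining part $\mathcal L_1$ has coefficients of size $O(\eps)$ in $C^1$. Its contribution is the integral of $\phi\,\partial_s\big(\mathcal L_1(v)\big)$ plus terms without second derivatives of $v$. After an integration by parts it is $O(\eps^{3/2})E$. We have $|\rho_\tau|\le8\omega^2$, so that $\rho_\tau-2\Phi'\le\eta$ everywhere. Hence the modified energy $E_*=E+P=(1+O(\sqrt\eps))E$ satisfies
\begin{equation}\label{eq:main}
 E_*'\le2\eta\eps E_*+C\eps\|v\|_{L^2(D)}^2+C\|F\|_2E_*^{1/2}
\end{equation}
for small $\eps$. From now on $\mathcal H_m$ carries the equivalent Hilbert norm $\|U\|^2=E_*(0)$, where $U$ stands for the Cauchy data of $v$ at $\tau=0$. As $\|v\|^2_{L^2(D)}\le CE_*$, we obtain in particular
\begin{equation}\label{eq:crude}
 \sup_{0\le\tau\le T}E_*^{1/2}\le(1+C\eps)\|U\|+C\int_0^T\|F\|_2\,\d\tau .
\end{equation}

For $F=0$ the inequality \eqref{eq:main} implies
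\begin{equation}
 \big(|\varkappa|-\e^{\eta\eps T}\big)\|U\|\le\|(\mathcal M-\varkappa)U\|+C\|v\|_{L^2((0,T)\times D)} .
\end{equation}
For fixed $\eps$ the map $U\mapsto v\in L^2((0,T)\times D)$ is compact by Rellich's theorem. Therefore $\mathcal M-\varkappa$ has closed range and finite-dimensional kernel for $|\varkappa|>\e^{\eta\eps T}$. The index of such operators is locally constant \cite[Section 19.1]{Hor}, and $\mathcal M-\varkappa$ is invertible for large $|\varkappa|$. By the analytic Fredholm theorem, the spectrum of $\mathcal M$ in $|\varkappa|>\e^{\eta\eps T}$ consists of isolated eigenvalues of finite algebraic multiplicity.

\subsection{Bounded frequencies away from resonance}\label{sec12}
We look for multipliers of the form $\varkappa=-\e^{\eps\zeta T}$. Let $\psi_l(y)=\sqrt{2/\pi}\sin l(y+\pi/2)$, $l\ge1$, be the Dirichlet eigenfunctions of the cross-section. For a pair $f=(f_+,f_-)\in C_c^\infty(\R;\C^2)$, to be chosen in Section~\ref{sec13}, we define
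\begin{equation}
 F_\zeta=\eps^{5/4}\e^{\eps\zeta\tau}\psi_1(y)\big(\e^{\i\omega\tau}f_+(X)+\e^{-\i\omega\tau}f_-(X)\big).
\end{equation}
Then $F_\zeta(\tau+T)=-\e^{\eps\zeta T}F_\zeta(\tau)$, and $\|F_\zeta\|_2=O(\eps)$ for bounded $\zeta$ and $0\le\tau\le T$.

In this and the next subsection $\eps$ runs through a sequence tending to zero, with any $m=m_\eps$ subject to \eqref{eq:m}. We assume that $v=v_\eps$ solves \eqref{eq:weak} and that
\begin{equation}\label{eq:seq}
\begin{aligned}
 &F=\theta_\eps F_{\zeta_\eps},\qquad v(\tau+T)=-\e^{\eps\zeta_\eps T}v(\tau),\qquad \|U\|\le C,\\
 &\zeta_\eps\to\zeta\in\C,\qquad \theta_\eps\to\theta\in\C .
\end{aligned}
\end{equation}
The function $\tilde v=\e^{-\eps\zeta_\eps\tau}v$ is antiperiodic. For $|s|\le2/\eps$ we expand it as
\begin{equation}
 \tilde v=\sum_{j\ \rm odd}\ \sum_{l\ge1}\e^{\i j\omega\tau}\psi_l(y)\,v_{jl}(s).
\end{equation}
By \eqref{eq:crude} the coefficients satisfy
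\begin{equation}\label{eq:tail}
 \sum_{j,l}\Big((j^2+l^2)\|v_{jl}\|_2^2+\|v_{jl}'\|_2^2\Big)\le C .
\end{equation}
We insert
\begin{equation}\label{eq:test}
 \varphi=\e^{-\eps\bar\zeta_\eps\tau}\e^{\i j\omega\tau}\psi_l(y)\varphi_0(s)
\end{equation}
into \eqref{eq:weak} and integrate over $(0,T)$. The left-hand side gives zero, because $p\bar\varphi$ is periodic. For each fixed pair $(j,l)$ we obtain from \eqref{eq:L}
\begin{equation}\label{eq:ode}
 -v_{jl}''+d_{jl}v_{jl}=\eps(q_0+q_1'),\qquad d_{jl}=(l^2-1)-(j^2-1)\omega^2,
\end{equation}
with $q_0$ and $q_1$ bounded in $L^2$. Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. By \eqref{eq:tail}, the function $W_{jl}(s)=\chi(\eps s)v_{jl}(s)$ satisfies an equation of the same form on the whole line. Its Fourier transform therefore obeys
\begin{equation}\label{eq:hat}
 \Big\|\frac{\xi^2+d_{jl}}{1+|\xi|}\,\widehat W_{jl}\Big\|_2\le C_{jl}\,\eps .
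\end{equation}

Since $\omega^2$ is irrational, $d_{jl}$ vanishes only for $(j,l)=(\pm1,1)$. Fix any other pair and split $W_{jl}$ into the parts with frequencies inside and outside the set $\{\xi:|\xi^2+d_{jl}|\le\eps^{3/4}\}$. By \eqref{eq:hat} the outer part is $O(\eps^{1/4})$ in $L^2$. The set has measure $O(\eps^{3/4})$, so the inner part is $O(\eps^{3/8})$ in $L^\infty$. The interval $|X|\le X_0$ has length $O(\eps^{-1/2})$ in the variable $s$, and thus the $L^2$-norm of $v_{jl}$ on it is $O(\eps^{1/8})$. Large values of $|j|+l$ are controlled uniformly by \eqref{eq:tail}. We conclude that
\begin{equation}\label{eq:nonres}
 \big\|\tilde v-\psi_1\big(\e^{\i\omega\tau}v_{1,1}+\e^{-\i\omega\tau}v_{-1,1}\big)\big\|_{L^2((0,T)\times D)}\to0 .
\end{equation}

\subsection{The resonance at $\xi=0$}\label{sec13}
For $(j,l)=(\pm1,1)$ we multiply the equation for $W_{jl}$ by $\overline{W_{jl}}$ and find $\|W_{jl}'\|_2^2\le C\eps$. The rescaled amplitudes
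\begin{equation}
 a_\pm^\eps(X)=\eps^{-1/4}\,W_{\pm1,1}(X/\sqrt\eps)
\end{equation}
are therefore bounded in $H^1(\R)$. Along a subsequence they converge weakly in $H^1$ and strongly in $L^2_{\rm loc}$ to a limit $a=(a_+,a_-)$. Together with \eqref{eq:nonres} this shows that
\begin{equation}\label{eq:vanish}
 a=0\quad\text{implies}\quad \|v\|_{L^2((0,T)\times D)}\to0 .
\end{equation}

To identify the limit we use \eqref{eq:test} with $(j,l)=(\pm1,1)$ and $\varphi_0(s)=\eps^{1/4}\varphi_1(X)$, where $\varphi_1\in C_c^\infty(\R)$. The contributions of $\mathcal R$ and of $\eps(b+\rho)v_s\bar\varphi_s$ are $O(\eps^{3/2})$. In the term $\eps k^2\rho v\bar\varphi$ we apply \eqref{eq:nonres} and
\begin{equation}
 2\omega k^2\int_{-\pi/2}^{\pi/2}\psi_1(y)^2\cos2\omega y\,\d y=-\frac2\pi\sin\pi\omega=\sigma .
\end{equation}
The remaining terms without $s$-derivatives multiply $a_\pm^\eps$ by
\begin{equation}
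 (1+\eps b)(\eps\zeta_\eps\pm\i\omega)^2+(1-\eps b)+k^2(1+\eps b)=\eps(\pm2\i\omega\zeta_\eps-2b)+O(\eps^2).
\end{equation}
Dividing by $\eps T$ and passing to the limit, we arrive at
\begin{equation}\label{eq:limit}
 \mathcal A(\zeta)a=\theta f,\qquad
 \mathcal A(\zeta)=\begin{pmatrix}H+2\i\omega\zeta&\sigma g\\ \sigma g&H-2\i\omega\zeta\end{pmatrix},\qquad H=-\partial_X^2-2b(X).
\end{equation}
In particular $a\in H^2(\R;\C^2)$.

We claim that $\mathcal A(\zeta)$ has a kernel for some $\zeta>2\eta$. The operator $H$ is self-adjoint, so
\begin{equation}
 K(\zeta)=\sigma\sqrt g\,(H+2\i\omega\zeta)^{-1}\sqrt g
\end{equation}
is compact on $L^2(\R)$ and holomorphic for $\re\zeta\ne0$. If $\mathcal A(\zeta)a=0$ and $a\ne0$, then $w=\sqrt g\,a_+$ is non-zero and satisfies $w=K(\zeta)K(-\zeta)w$. Conversely, any such $w\ne0$ yields an element of the kernel through
\begin{equation}
 a_-=-\sigma(H-2\i\omega\zeta)^{-1}\sqrt g\,w,\qquad a_+=-\sigma(H+2\i\omega\zeta)^{-1}ga_- .
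\end{equation}
For real $\zeta>0$ we have $K(-\zeta)=K(\zeta)^*$ and $\|K(\zeta)\|\le\sigma/(2\omega\zeta)$. By the analytic Fredholm theorem, the points in $\re\zeta>0$ at which $\mathcal A(\zeta)$ has a kernel form a discrete set.

Now take $\zeta=2\eta$, which means $2\omega\zeta=\sigma/2$. With $\varphi_*$ from \eqref{eq:plateau}, the function $w_*=(H+\i\sigma/2)\varphi_*$ is supported where $g=1$ and $b=0$. Hence $\|w_*\|_2\le3\sigma/4$ and $K(2\eta)w_*=\sigma\varphi_*$, so that $\|K(2\eta)\|\ge4/3$. By continuity there is $\zeta_0>2\eta$ with $\|K(\zeta_0)\|=1$. Then $1$ is an eigenvalue of the compact non-negative operator $K(\zeta_0)K(\zeta_0)^*$, and the claim follows.

Let $a^0\ne0$ belong to the kernel of $\mathcal A(\zeta_0)$. We choose $f\in C_c^\infty(\R;\C^2)$ with $\int(f_+a^0_++f_-a^0_-)\,\d X\ne0$. The operator $\mathcal A(\zeta_0)$ is symmetric for this bilinear pairing, and therefore
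\begin{equation}\label{eq:nosol}
 \mathcal A(\zeta_0)a=f\quad\text{has no solution }a\in H^2(\R;\C^2).
\end{equation}

\subsection{Combining the three zones}\label{sec14}
Let $B$ be a closed disc with centre $\zeta_0$ and radius less than $\eta$, so small that $\mathcal A(\zeta)$ is injective for all $\zeta\in\partial B$. Suppose that, for a sequence $\eps\to0$ and some $m=m_\eps$, none of the numbers $\varkappa=-\e^{\eps\zeta T}$ with $\zeta\in B$ is an eigenvalue of $\mathcal M$. Since $\re\zeta>\eta$ on $B$, these numbers belong to the resolvent set by Section~\ref{sec11}. Let $Z_\zeta$ be the Cauchy data at $\tau=T$ of the solution with source $F_\zeta$ and zero data at $\tau=0$. Then
\begin{equation}
 U_\zeta=(\varkappa-\mathcal M)^{-1}Z_\zeta
\end{equation}
is holomorphic in $\zeta$ near $B$. The solution with data $U_\zeta$ and source $F_\zeta$ satisfies $v(\tau+T)=\varkappa v(\tau)$.

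We first show that $\max_{\partial B}\|U_\zeta\|$ stays bounded as $\eps\to0$. Otherwise there are, along a subsequence, points $\zeta_\eps\to\zeta$ in $\partial B$ with $\theta_\eps=\|U_{\zeta_\eps}\|^{-1}\to0$. After multiplication by $\theta_\eps$ the corresponding solutions satisfy \eqref{eq:seq} with $\theta=0$ and $\|U\|=1$. By \eqref{eq:limit} and the choice of $B$ their limit is $a=0$, and \eqref{eq:vanish} applies. We integrate \eqref{eq:main} over one period and use \eqref{eq:crude} to obtain
\begin{equation}
 \e^{2\eps T\re\zeta_\eps}-1=E_*(T)-E_*(0)\le2\eta\eps T+o(\eps).
\end{equation}
This gives $\re\zeta\le\eta$, which is false.

By the maximum principle $\|U_{\zeta_0}\|$ is bounded as well. The solutions with data $U_{\zeta_0}$ thus satisfy \eqref{eq:seq} with $\zeta_\eps=\zeta_0$ and $\theta_\eps=1$. Their limit solves $\mathcal A(\zeta_0)a=f$, in contradiction to \eqref{eq:nosol}. So no such sequence $\eps\to0$ exists, and we have proved the following.

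\begin{thm}\label{thm1}
For all sufficiently small $\eps$ and all integers $m$ with $|m-kR|\le1/\eps$ the following statements hold.
\begin{enumerate}
\item The periodic obstacle $\mathcal O_\eps(t)$ is strictly star-shaped, and $|V|\le C\eps$.
\item In the region $|\varkappa|>\e^{\eta\eps T}$ the spectrum of $\mathcal M$ on $\mathcal H_m$ consists of isolated eigenvalues of finite algebraic multiplicity.
\item There is at least one eigenvalue in this region. It can be chosen as $\varkappa=-\e^{\eps\zeta T}$ with $\zeta\to\zeta_0>2\eta$ as $\eps\to0$.
\end{enumerate}
\end{thm}

\section{Rays and growth of solutions}\label{sec2}
It remains to show that the obstacles of Section~\ref{sec1} trap no rays, and to pass from Floquet solutions to solutions with compactly supported data.

\subsection{Escape of rays}
By a \emph{ray} we mean a generalised bicharacteristic of \eqref{eq:DP} in the sense of \cite{MS78}, \cite[Definition 24.3.7]{Hor}, parametrised by $t$. A periodic obstacle is \emph{non-trapping} if for every ball there is a bound on the length of the time intervals during which a ray can stay in it.

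Changing the sign of the covector if necessary, we write it as $(-|\xi|,\xi)$. The interior conormal of the space-time boundary is $(-V,\nu)$. The definition of a ray then gives the following description. The curve $x(t)$ is continuous. There is a set of isolated reflection times, at which $\xi$ jumps by $\mu\nu$ and $|\xi|$ jumps by $\mu V$ with some $\mu>0$. At all other times, including limit points of reflection times, $(x,\xi)$ is differentiable and
\begin{equation}\label{eq:ray}
 \dot x=\frac\xi{|\xi|},\qquad \dot\xi=\mu\nu,\qquad \frac{\d}{\d t}|\xi|=\mu V,\qquad \mu\ge0,
\end{equation}
where $\mu=0$ except at gliding points.

Consider any strictly star-shaped periodic obstacle. By compactness $x\cdot\nu\ge\delta$ for some $\delta>0$. Put $q=x\cdot\xi/|\xi|$, so that $\frac{\d}{\d t}|x|^2=2q$. Assume that a ray stays in $|x|\le L$ from time $t_0$ on. As long as $q<-\delta$, the quantity $|x|^2$ decreases at a rate of at least $2\delta$. Hence there is a time $t_1\le t_0+1+L^2/(2\delta)$, not a reflection time, with $q(t_1)\ge-\delta$. For $t\ge t_1$ we define
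\begin{equation}
 G(t)=x\cdot\xi-\beta(t)|\xi|,\qquad \beta(t)=\min(\delta,\,t-t_1-\delta),
\end{equation}
and take $G$ right-continuous. Since $|\beta|\le\delta$ and $|V|<1$, each jump of $G$ equals $\mu(x\cdot\nu-\beta V)\ge0$. By \eqref{eq:ray} the right derivative of $G$ is
\begin{equation}
 (1-\dot\beta)|\xi|+\mu(x\cdot\nu-\beta V)\ge0 .
\end{equation}
Thus $G$ is non-decreasing. From $G(t_1)\ge0$ we get $q\ge\delta$ for $t\ge t_1+2\delta$, and consequently $|x(t)|^2\ge2\delta(t-t_1-2\delta)$. This bounds the time spent in the ball, however much $|\xi|$ is amplified on the way.

\begin{thm}\label{thm2}
Every strictly star-shaped periodic obstacle is non-trapping. If $x\cdot\nu\ge\delta>0$, then no ray stays in the ball $|x|\le L$ for longer than $L^2/\delta+2\delta+1$.
\end{thm}

\subsection{Growth of the energy}
Fix $\eps$, $m$ and an eigenvalue $\varkappa$ as in Theorem~\ref{thm1}. From now on constants may depend on these choices. An eigenvector gives a finite energy solution with $u(t+T,\cdot)=\varkappa u(t,\cdot)$. Different values of $m$ give linearly independent solutions, and at least $1/\eps$ values are admissible.

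Let $\Pi\ne0$ be the Riesz projection of $\varkappa$ in $\mathcal H_m$. Real data in $C_c^\infty(\Omega(0))^2$ span a dense subspace of $\mathcal H_m$, so $\Pi U\ne0$ for one such $U$. The range of $\Pi$ is finite-dimensional, and $\varkappa^{-j}\mathcal M^j\Pi U$ is a non-zero polynomial in $j$. Therefore $\|\mathcal M^jU\|\ge c|\varkappa|^j$ with $c>0$. By well-posedness and periodicity, the energy at any time is comparable to the energy at the preceding multiple of $T$. Hence it is at least $c\,\e^{2\gamma t}$, where $\gamma=T^{-1}\log|\varkappa|>0$.

Let $E_{\rm loc}(t)$ be the energy of $u$ in $\Omega(t)\cap\{|x|\le L\}$, where the ball contains all $\mathcal O_\eps(t)$. The first line of \eqref{eq:E} bounds $E'$ by the energy in $D$. The change of variables \eqref{eq:Psi} preserves the slabs $0<t<jT$, and so
\begin{equation}
 \int_0^{jT}E_{\rm loc}(t)\,\d t\ge c\big(E(jT)-E(0)\big)\ge c'\e^{2\gamma jT}
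\end{equation}
for large $j$. This rules out $E_{\rm loc}(t)=o(\e^{2\gamma t})$. Together with Theorems~\ref{thm1} and~\ref{thm2} we obtain our main result.

\begin{thm}\label{thm3}
Let $n\ge3$, $V_0>0$ and $J\in\mathbb N$. There is a smooth, strictly star-shaped and non-trapping periodic obstacle in $\R^n$ with $|V|\le V_0$ which has the following properties.
\begin{enumerate}
\item Problem \eqref{eq:DP} has $J$ linearly independent finite energy solutions with
$$u_j(t+T,\cdot)=\varkappa_ju_j(t,\cdot),\qquad |\varkappa_j|>1.$$
\item There are $c,\gamma,L>0$ and a real solution with data in $C_c^\infty(\Omega(0))^2$ such that
\begin{align*}
 &\int_{\Omega(t)}\big(|u_t|^2+|\nabla u|^2\big)\,\d x\ge c\,\e^{2\gamma t}\qquad\text{for all }t\ge0,\\
 &\limsup_{t\to\infty}\,\e^{-2\gamma t}\int_{\Omega(t)\cap\{|x|\le L\}}\big(|u_t|^2+|\nabla u|^2\big)\,\d x>0 .
\end{align*}
\end{enumerate}
\end{thm}

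{\bf Remark.} The spectral hypothesis in the decay theorems for non-trapping periodic obstacles can therefore not be omitted. Moreover, no bound on the speed which is independent of the shape ensures bounded energy outside star-shaped obstacles. The construction needs both the slot and the angular variable. It does not decide the question for convex obstacles or for $n=2$.

\subsection{Periodic media}
The same argument applies to the equation
\begin{equation}\label{eq:media}
 u_{tt}-\Div\big(A(t,x)\nabla u\big)=0\qquad\text{in }\R\times\R^n,
\end{equation}
and no change of variables is needed. We keep $g$, $b$ and $R=\eps^{-3}$, put $r=|x|$, $s=r-R$ and $X=\sqrt\eps\,s$, and choose
\begin{equation}
 A=1-2\eps b(X)+\eps\rho,\qquad \rho=2g(X)\cos2t .
\end{equation}
By \eqref{eq:bg} we have $\partial_rA\le0$. Let $u=r^{-(n-1)/2}Y_m(x/r)\,v(t,r)$, where $Y_m$ is now a harmonic on $\mathbb S^{n-1}$ and $|m-R|\le1/\eps$. For $|s|\le2/\eps$ the Lagrangian density is
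\begin{equation}
 \mathcal L(v)=|v_t|^2-(1-2\eps b+\eps\rho)\big(|v_s|^2+|v|^2\big)+\mathcal R(v),
\end{equation}
with a remainder as in \eqref{eq:L}. We repeat Section~\ref{sec1} without the variable $y$, using $\omega=k=\sigma=1$, $T=\pi$, $\eta=1/8$ and $D=\{|X|\le X_0\}$.

The proof of \eqref{eq:main} used only that the coefficients are constant up to $O(\eps)$ in $C^1$, together with \eqref{eq:E} and $|\rho_t|\le8\omega^2$. All three facts still hold. In \eqref{eq:ode} the numbers $d_{jl}$ are replaced by $1-j^2$, which vanish only for $j=\pm1$. The resonant amplitudes are multiplied by
\begin{equation}
 (\eps\zeta_\eps\pm\i)^2+1-2\eps b=\eps(\pm2\i\zeta_\eps-2b)+O(\eps^2)
\end{equation}
and coupled by $\eps g$. So the limit system is again \eqref{eq:limit}, and \eqref{eq:plateau} remains true for $\sigma=1$. Sections~\ref{sec13} and~\ref{sec14} now give an isolated eigenvalue outside the unit circle, and the growth of the energy follows as above. Finally we rescale time so as to divide $A$ by $1-2\eps$. Then $A\ge1$ everywhere and $A=1$ for large $|x|$.

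With $c=\sqrt A$ the rays satisfy $\dot x=c\,\xi/|\xi|$ and $\dot\xi=-|\xi|\nabla c$. For $q=x\cdot\xi/|\xi|$ this gives
\begin{equation}
 \dot q=c-r\,\partial_rc\,\Big(1-\frac{q^2}{r^2}\Big)\ge1 .
\end{equation}
Since $|q|\le|x|$, no ray stays in the ball $|x|\le L$ for longer than $2L$.

\begin{thm}\label{thm4}
Let $n\ge3$ and $J\in\mathbb N$. There is a smooth time-periodic function $A\ge1$, radial and non-increasing in $|x|$ and equal to $1$ outside a ball, such that \eqref{eq:media} is non-trapping and both conclusions of Theorem~\ref{thm3} hold with $\Omega(t)=\R^n$. The function $A-1$ can be chosen arbitrarily small in any prescribed $C^j$-norm.
\end{thm}

\begin{thebibliography}{CoRa08}
\bibitem[CPR09]{CPR09}
F. Colombini, V. Petkov, J. Rauch, {\em Exponential growth for the wave equation with compact time-periodic positive potential}, Comm. Pure Appl. Math. 62 (2009) 565--582.
\bibitem[CoRa08]{CR08}
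F. Colombini, J. Rauch, {\em Smooth localized parametric resonance for wave equations}, J. Reine Angew. Math. 616 (2008) 1--14.
\bibitem[CoSt76]{CS76}
J. Cooper, W. Strauss, {\em Energy boundedness and decay of waves reflecting off a moving obstacle}, Indiana Univ. Math. J. 25 (1976) 671--690.
\bibitem[CoSt82]{CS82}
\bysame, {\em Scattering of waves by periodically moving bodies}, J. Funct. Anal. 47 (1982) 180--229.
\bibitem[CDM01]{CDM01}
M. Crocce, D.A.R. Dalvit, F.D. Mazzitelli, {\em Resonant photon creation in a three-dimensional oscillating cavity}, Phys. Rev. A 64 (2001) 013808.
\bibitem[H\"or85]{Hor}
L. H\"ormander, {\em The analysis of linear partial differential operators III}, Springer, Berlin, 1985.
\bibitem[Kia10]{Kian10}
Y. Kian, {\em Strichartz estimates for the wave equation with a time-periodic non-trapping metric}, Asymptot. Anal. 68 (2010) 41--76.
\bibitem[MeSj78]{MS78}
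R.B. Melrose, J. Sj\"ostrand, {\em Singularities of boundary value problems I, II}, Comm. Pure Appl. Math. 31 (1978) 593--617 and 35 (1982) 129--168.
\bibitem[Moo70]{Moore70}
G.T. Moore, {\em Quantum theory of the electromagnetic field in a variable-length one-dimensional cavity}, J. Math. Phys. 11 (1970) 2679--2691.
\bibitem[Mor61]{Mor61}
C.S. Morawetz, {\em The decay of solutions of the exterior initial-boundary value problem for the wave equation}, Comm. Pure Appl. Math. 14 (1961) 561--568.
\bibitem[MRS77]{MRS77}
C.S. Morawetz, J.V. Ralston, W.A. Strauss, {\em Decay of solutions of the wave equation outside nontrapping obstacles}, Comm. Pure Appl. Math. 30 (1977) 447--508.
\bibitem[Pet89]{Pet89}
V. Petkov, {\em Scattering theory for hyperbolic operators}, North-Holland, Amsterdam, 1989.
\bibitem[Pet06]{Pet06}
\bysame, {\em Local energy decay and Strichartz estimates for the wave equation with time-periodic perturbations}, in: {\em Phase space analysis of partial differential equations}, Birkh\"auser, Boston, 2006.
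\bibitem[PoRa89]{PR89}
G. Popov, Ts. Rangelov, {\em Exponential growth of the local energy for moving obstacles}, Osaka J. Math. 26 (1989) 881--895.
\bibitem[StVo95]{SV95}
P. Stefanov, G. Vodev, {\em Distribution of resonances for the Neumann problem in linear elasticity outside a strictly convex body}, Duke Math. J. 78 (1995) 677--714.
\bibitem[Wir08]{Wirth08}
J. Wirth, {\em On the influence of time-periodic dissipation on energy and dispersive estimates}, Hiroshima Math. J. 38 (2008) 397--410, arXiv:math/0510343.
\bibitem[Yag01]{Yag01}
K. Yagdjian, {\em Parametric resonance and nonexistence of the global solution to nonlinear wave equations}, J. Math. Anal. Appl. 260 (2001) 251--268.
\end{thebibliography}
\end{document}
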